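\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vph}{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\title{\bf Uniqueness of complete Ricci flows on three-manifolds of nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\parskip=6pt

\begin{abstract}
We show that a complete Ricci flow on a three-manifold is determined by its initial metric whenever that metric has nonnegative Ricci curvature. No upper curvature bound, growth condition or non-collapsing hypothesis is imposed at any time. In higher dimensions we obtain the same conclusion for weakly PIC1 flows whose completeness holds at a polylogarithmic rate.
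\end{abstract}

\section{Introduction}

A solution of the Ricci flow equation
\begin{equation}
\partial_t g(t)=-2\Ric_{g(t)}
\end{equation}
is determined by its initial metric if the underlying manifold $M$ is closed \cite{Ham}, or if one considers only complete solutions of bounded curvature \cite{CZ,Kot}. Once the curvature bound is dropped, one must ask whether completeness alone stops information from entering at infinity. On surfaces it does. Topping \cite{Top} proved uniqueness with no further hypothesis, complementing the existence theory of Giesen and Topping \cite{GT}.

In higher dimensions, the known results of this kind need uniform control on the initial metric. Chen \cite{Chen} treated three-manifolds that are non-collapsed and have bounded nonnegative sectional curvature. Lee \cite{Lee} proved uniqueness among flows with $|\Rm|\le C/t$, which removes Chen's upper curvature bound but keeps the non-collapsing. Huang and Peng \cite{HP1,HP2} recently extended Perelman's pseudolocality theorem to all complete flows. They deduced uniqueness when its hypotheses hold at a uniform scale, and also for flat initial metrics. Flower, Lee and Schulze \cite{FLS} allow singular initial data, for flows with scaling invariant curvature bounds.

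A collapsed manifold of nonnegative curvature lies outside the reach of these methods. Cabezas-Rivas and Wilking \cite{CW} constructed a complete Ricci flow from every complete three-manifold of nonnegative sectional curvature, and found such flows whose curvature is unbounded at every time. We prove that the sign of the initial Ricci curvature is enough for uniqueness.

\begin{thm}[Main Theorem]\label{main}
Let $(M^3,g_0)$ be a complete Riemannian manifold with $\Ric\ge0$. If $g(t)$ and $\bar g(t)$, $t\in[0,T]$, are smooth complete Ricci flows with $g(0)=\bar g(0)=g_0$, then they coincide on $[0,T]$.
\end{thm}

Most of the proof works in every dimension $n\ge3$. Extend $g$ complex bilinearly, and for a simple complex two-vector $v=z\wedge w$ put $q(v)=g(z,z)g(w,w)-g(z,w)^2$. A metric is \emph{weakly PIC1} if $\Rm(v,\bar v)\ge0$ for all simple $v$ with $q(v)=0$. For $n=3$ this means $\Ric\ge0$. We write $d_t$, $B_t$ and $dV_t$ for the distance, balls and volume measure of $g(t)$. We take $M$ connected and fix $p\in M$.

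\begin{thm}\label{general}
Let $g(t)$ and $\bar g(t)$, $t\in[0,T]$, be complete weakly PIC1 Ricci flows on a noncompact manifold $M^n$, with $g(0)=\bar g(0)$. Suppose that
\begin{equation}\label{logc}
\limsup_{L\to\infty}\ \frac{d_T\big(p,\partial B_0(p,L)\big)}{(\log L)^6}=\infty,
\end{equation}
and likewise for $\bar g$. Then the two flows coincide.
\end{thm}

Completeness of $g(T)$ says exactly that the numerator in \eqref{logc} tends to infinity. For $n=3$ we will show that the rate \eqref{logc} is automatic for a short time. For $n\ge4$ we verify it only for the initial metrics in Section \ref{further}, and the curvature condition is assumed along the flows. We do not address existence, for which see \cite{CW,ST,Lai1,Lai2}.

On a surface, Topping first orders the two flows, and then controls the flux of area from infinity, building on Rodriguez, V\'azquez and Esteban \cite{RVE}. Our proof has the same two parts. To order the flows we use the harmonic map heat flow between them, the gauge of \cite{CZ,Lee}. Lee and Tam \cite{LT} showed that it preserves $1$-Lipschitz maps into closed targets of nonnegative curvature operator, and Lee, Tam and Wan \cite{LTW} have related results under PIC1 conditions for area non-increasing maps moving by mean curvature. We find that for weakly PIC1 targets the harmonic map heat flow preserves the condition that the differential lies in the convex hull of $SO(n)$. This yields contracting maps in both directions between the two flows, and an estimate for the flux of volume shows that they are isometries.

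\section{Applications of uniqueness}

Let $g(t)$ be a complete Ricci flow on a three-manifold with $\Ric_{g(0)}\ge0$. Every isometry of $g(0)$ is an isometry of $g(t)$, as one sees by comparing the flow with its pull-back. If $g(0)$ is the initial metric of a complete soliton flow, or of a complete product flow, then $g(t)$ is that flow while both exist.

In dimension three, Theorem \ref{main} also makes the known constructions canonical. Those of \cite{CW,ST} involve choices of approximations and subsequences. For initial metrics with $\Ric\ge0$, the resulting complete flows do not depend on these choices, and they agree with each other and with Shi's flow \cite{Shi} on any common time interval.

\section{Proof of Theorems \ref{main} and \ref{general}}

A linear map $A$ between oriented Euclidean $n$-spaces is diagonal in suitable positively oriented orthonormal bases, with entries $\la_1\ge\dots\ge\la_{n-1}\ge|\la_n|$. The quantity
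$$\Sigma=\la_1+\dots+\la_{n-1}-\la_n$$
is the maximum of $\langle A,Q\rangle$ over orientation-reversing isometries $Q$. Call $A$ \emph{admissible} if
$$\la_1\le1\qquad\text{and}\qquad\Sigma\le n-2.$$
These inequalities describe the convex hull of $SO(n)$, cf.\ \cite{Horn}. A \emph{comparison map} from $g$ to $\bar g$ is a smooth family of maps $F(\cdot,t):(M,g(t))\to(M,\bar g(t))$ that starts at the identity, has $dF$ admissible everywhere, and solves $\partial_tF=\tau(F):=\tr\nabla dF$.

In the next two lemmas, $g(t)$ and $\bar g(t)$, $t\in[0,T]$, are complete weakly PIC1 flows on an oriented noncompact manifold, with the same initial metric.

\begin{lemma}[Comparison]\label{comparison}
If $g$ satisfies \eqref{logc}, then for each $T'<T$ there is a comparison map from $g$ to $\bar g$ on $[0,T']$.
\end{lemma}

\begin{lemma}[Rigidity]\label{rigidity}
If there are comparison maps from $g$ to $\bar g$ and from $\bar g$ to $g$ on $[0,T]$, then $g=\bar g$.
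\end{lemma}

Theorem \ref{general} follows at once, since \eqref{logc} passes to the orientable double cover. The third lemma is special to dimension three.

\begin{lemma}[Distance estimate]\label{distance}
Let $g(t)$ be a complete Ricci flow with $\Ric\ge0$ on a noncompact three-manifold. Then there are $T_0>0$ and $L_j\to\infty$ with $d_{T_0}(p,\partial B_0(p,L_j))\ge L_j/3$.
\end{lemma}

To prove Theorem \ref{main} we may assume that $M$ is noncompact. By Chen, Xu and Zhang \cite{CXZ}, every complete three-dimensional Ricci flow preserves $\Ric\ge0$. Let $[0,t_*]$ be the largest interval on which the flows agree. If $t_*<T$, we restart both at $t_*$. Lemma \ref{distance} and Theorem \ref{general} show that they agree a little longer, a contradiction.

It remains to prove the three lemmas.

\section{Estimates along the flow}

From now on $g(t)$, $t\in[0,T]$, is a complete weakly PIC1 flow on a noncompact manifold, $R$ is its scalar curvature and $\Box=\partial_t-\Delta$. Constants $C,c$ may depend on the flows, while $C_n$ depends only on $n$. Differential inequalities for distances and eigenvalues are meant in the barrier sense.

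Taking $v=e_i\wedge(e_j+\sqrt{-1}e_k)$ shows that the sectional curvatures in any orthonormal frame satisfy
\begin{equation}\label{ric2}
K_{ij}+K_{ik}\ge0\qquad(i,j,k\text{ distinct}).
\end{equation}
Hence $\Ric\ge0$ and $g(t)$ is nonincreasing. By Bishop--Gromov,
\begin{equation}\label{vol}
\Vol_tB_t(x,r)\ge c\,r^n\big(1+d_t(p,x)/r\big)^{-n}\qquad(r\le1+\sqrt T).
\end{equation}

Perelman's inequality $\Box d_t(p,\cdot)\ge-C$ away from $p$ \cite[Lemma 8.3]{Per} uses only the curvature near $p$. Modifying the distance near $p$ and adding $Ct$, we obtain a function $\hat d$ with
$$0\le\hat d-d_t(p,\cdot)\le C,\qquad|\nabla\hat d|\le1,\qquad\Box\hat d\ge0.$$
The barriers $\ep e^{\hat d+2t}$ give the maximum principle for subsolutions growing at most polynomially in $\hat d$. As in \cite{Chen}, we also localise using
\begin{equation}\label{omega}
\omega=t^{-1}+6(L-\hat d)^{-2},\qquad\Box\omega\ge-\omega^2\quad\text{on }\{\hat d<L\}.
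\end{equation}

The next lemma is the finite-time form of an argument used for ancient flows in \cite{BCW,LN}.

\begin{lemma}\label{sec}
The sectional curvatures of $g(t)$ are at least $-C_n/t$.
\end{lemma}

\begin{proof}
Let $m$ be the maximum of $-\Rm(v,\bar v)-A\omega|q(v)|$ over simple unit $v$. Since the flow is weakly PIC1, $\limsup m\le0$ at the parabolic boundary of $\{\hat d<L\}$. Suppose $m>0$ at a point, with maximiser $v$, and put $S=\Rm+m\,\mathrm{Id}$. Then $q(v)\ne0$, and $v$ minimises $S(v,\bar v)+A\omega|q(v)|$ among all simple two-vectors.

As $q$ is $SO(n,\mathbb C)$-invariant, $v$ minimises $S(v,\bar v)$ on its orbit. Wilking \cite[proof of Theorem 1]{Wil} shows that this implies $S^\#(v,\bar v)\ge0$. Up to a factor, $v=(e_1+\sqrt{-1}\mu e_2)\wedge(e_3+\sqrt{-1}\nu e_4)$ with $0\le\nu\le\mu<1$, and $\nu=0$ if $n=3$. For this two-vector $q=(1-\mu^2)(1-\nu^2)$. Varying the length of $e_1$ changes $q$ at the rate $2(1-\nu^2)\ge2\sqrt q$, so the first variation gives $|S(v)|^2\ge C_n^{-1}A^2\omega^2|q(v)|$.

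The reaction term for $\Rm$ is a positive multiple of $\Rm^2+\Rm^\#$. For $A=A(n)$ large, \eqref{omega} therefore gives $\Box m\le C(L)m$ wherever $m>0$. Thus $m\le0$, and we let $L\to\infty$.
\end{proof}

In particular $|\Rm|\le C_n(R+1/t)$. Petrunin \cite{Pet} proved that on a complete manifold with sectional curvature at least $-1$, the integral of $R$ over a unit ball is at most $C_n$. By scaling,
\begin{equation}\label{pet}
\int_{B_t(x,r)}R\,dV_t\le C_nr^{n-2}\qquad(r\le\sqrt t).
\end{equation}
Following \cite{CW}, we will use this to limit the loss of volume.

For a symmetric tensor $k$ and a two-plane $P$, let $\tr_Pk$ be the trace of $k$ on $P$. Call $k$ \emph{two-nonnegative} if all these traces are nonnegative. Let $\Box_Lk=(D_t-\Delta)k-2\Rm*k$ be the Lichnerowicz heat operator in evolving orthonormal frames, where $(\Rm*k)_{ii}=\sum_jK_{ij}k_j$ for diagonal $k$. Recall that $\Box_L\Ric=0$, that $\Box_Lg=-2\Ric$, and that $\Box_L\nabla^2f=0$ when $\Box f=0$. If the two lowest eigenvalues of $k$ satisfy $k_1+k_2=0$, then on the corresponding plane
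\begin{equation}\label{null}
\tr_P(\Rm*k)=\sum_{j\ge3}(K_{1j}+K_{2j})k_j\ge0.
\end{equation}
This gives a tensor version of the Laplacian estimate of Bamler and Zhang \cite{BZ}.

\begin{lemma}\label{heat}
Each $1$-Lipschitz function on $(M,g(0))$ is the initial value of a solution of $\Box f=0$ with $|\nabla f|\le1$ and
\begin{equation}\label{hess}
|\tr_P\nabla^2f|\le\sqrt t\,\tr_P\Ric+4/\sqrt t\qquad\text{for all }P.
\end{equation}
If the initial value is smooth with $\nabla^2f\ge-g$, then also $\tr_P\nabla^2f\ge-\tr_P\Ric-6$.
\end{lemma}

\begin{proof}
By approximation we may take smooth data. Dirichlet problems on an exhaustion give a solution with $|f|\le C+\hat d$. We have $\Box|\nabla f|^2=-2|\nabla^2f|^2$. Bernstein's argument, applied to $\chi(\hat d/L)^2|\nabla f|^2+CL^{-2}f^2$ with a cut-off $\chi$, bounds $|\nabla f|$. The maximum principle then gives $|\nabla f|\le1$.

For a constant $\ep>0$ put
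$$k=\nabla^2f+\ep\Ric+\psi g,\qquad\psi=\ep\omega+\ep^{-1}(1-|\nabla f|^2).$$
Suppose $\tr_Pk$ vanishes for a first time in $\{\hat d<L\}$. There $|\nabla^2f|^2\ge\frac12(\ep\tr_P\Ric+2\psi)^2$, so
$$\tr_P\Box_Lk=2\ep\Box\omega+4\ep^{-1}|\nabla^2f|^2-2\psi\tr_P\Ric\ge-2\ep\omega^2+8\ep^{-1}\psi^2>0.$$
Together with \eqref{null}, this is a contradiction. Let $L\to\infty$, choose $\ep=\sqrt t$, and repeat with $-f$. For the last assertion take $\ep=1$ and replace $t^{-1}$ by $2$ in $\omega$.
\end{proof}

Define
$$\vph(x,t)=\int_0^tR(x,s)\,ds,\qquad\text{so that}\qquad dV_t=e^{-\vph}dV_0.$$
Summing \eqref{hess} over coordinate planes gives
\begin{equation}\label{ft}
|\partial_tf|\le\sqrt tR+2n/\sqrt t,\qquad|f(x,t)-f(x,0)|\le\sqrt t\,(4n+\vph(x,t)).
\end{equation}
With initial value $d_0(x,\cdot)$, we deduce
\begin{equation}\label{dist}
d_t(x,y)\ge d_0(x,y)-\sqrt t\,\big(8n+\vph(x,t)+\vph(y,t)\big).
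\end{equation}

\begin{lemma}\label{survive}
Let $\ell=2+d_t(p,x)$. Then $B_t(x,1)$ contains a point at which $\vph(\cdot,t)\le C\log\ell$. Consequently the heat solution $f$ starting at $d_0(p,\cdot)$ satisfies
\begin{equation}\label{fd}
d_t(p,x)-C\log\ell\le f(x,t)\le d_t(p,x)+C.
\end{equation}
\end{lemma}

\begin{proof}
On $B=B_t(x,1)$ we have $\vph\ge c(d_0(p,\cdot)-\ell)_+-C$ by \eqref{dist}. Hence $\int_Be^{\vph/2}dV_t=\int_Be^{-\vph/2}dV_0\le C\ell^n$, and \eqref{vol} gives the first claim. Now use \eqref{ft} at this point and at $p$, together with $|\nabla f|\le1$.
\end{proof}

Finally, let $F$ solve $\partial_tF=\tau(F)$ between two Ricci flows. In evolving orthonormal frames, the Ricci curvature of the domain cancels from the Bochner formula. At a point where $dF$ is diagonal, the diagonal entries of $(D_t-\Delta)dF$ are
\begin{equation}\label{react}
N_i=-\la_i\sum_{k\ne i}K_{ik}h_k,\qquad h_k=1-\la_k^2,
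\end{equation}
where $K_{ik}$ are the sectional curvatures of the \emph{target}. Let $h=\mathrm{Id}-dF\,dF^*$ and $a=\tr h=n-|dF|^2$.

\begin{lemma}\label{algebra}
Suppose that \eqref{ric2} holds, that all $K_{ik}\ge-\Gamma$ with $\Gamma\ge0$, and that $\la_1\le1$. Put $e=\Sigma-(n-2)$. Then:
\begin{enumerate}
\item[(i)] $N_1\le2\Gamma(1-\la_1+e_+)$;
\item[(ii)] $N_1+\dots+N_{n-1}-N_n\le C_n\Gamma|e|$;
\item[(iii)] if $e\le0$, then $h$ is a nonnegative combination of orthogonal projections onto two-planes;
\item[(iv)] $\Box a\ge2|\nabla dF|^2+2(1-a)_+\langle h,\Ric\rangle$, with $\Ric$ that of the target.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonnegative vector with no entry exceeding the sum of the others is a nonnegative combination of the vectors $e_j+e_k$, $j\ne k$. We have $1-\la_n=\sum_{k<n}(1-\la_k)+e$. The function $s\mapsto1-(1-s)_+^2$ is nondecreasing, subadditive and $2$-Lipschitz on $[0,\infty)$. So the largest entry $h_n$ satisfies $h_n\le\sum_{k<n}h_k+2e_+$, which gives (iii). After lowering $h_n$ by at most $2(1-\la_1+e_+)$, the vector $(h_2,\dots,h_n)$ is also such a combination. With \eqref{ric2} this gives (i).

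For (ii), let $(x_1,\dots,x_n)=(\la_1,\dots,\la_{n-1},-\la_n)$. The left side is $-\sum_{i<k}K_{ik}c_{ik}$, where
$$c_{ik}=(x_i+x_k)(1-x_ix_k)\ge0.$$
We may replace $K_{ik}$ by $\min(K_{ik},\Gamma)$, which preserves \eqref{ric2}. The expression is then $C_n\Gamma$-Lipschitz in $x\in[-1,1]^n$. The numbers $p_i=(1-x_i)/2\ge0$ sum to $1-e/2$, so it suffices to check the sign when $\sum p_i=1$. In that case
$$c_{ik}=4\big[(1-p_i)p_k+(1-p_k)p_i\big]\sum_{l\ne i,k}p_l,$$
and hence
$$\sum_{i<k}K_{ik}c_{ik}=4\sum_i(1-p_i)\sum_{\substack{k<l\\k,l\ne i}}p_kp_l(K_{ik}+K_{il})\ge0.$$

For (iv), \eqref{react} gives $\Box a=2|\nabla dF|^2+2\sum_{i\ne k}K_{ik}(1-h_i)h_k$. Form a random set $S$ by including each $k$ independently with probability $h_k$. The last sum is the expectation of $\sum_{i\notin S,\,k\in S}K_{ik}$. This is always nonnegative by \eqref{ric2}, because $S$ or its complement has at least two elements. It equals $\Ric_{kk}$ when $S=\{k\}$, which has probability at least $h_k(1-a)_+$.
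\end{proof}

\section{Proof of rigidity, Lemma \ref{rigidity}}

Let $F$ and $\bar F$ be the two comparison maps. A bar will indicate that the roles of the flows are exchanged. Let $f$ and $\bar f$ be the heat solutions starting at $d_0(p,\cdot)$. They are proper on $M\times[0,T]$ by \eqref{fd}. The discrepancy between the flows is measured by
$$w=f-\bar f\circ F.$$
Call a time \emph{$(\eta,L)$-bad} if $w\ge\eta L$ somewhere on $\{f\le3L\}$, or $\bar w\ge\eta L$ somewhere on $\{\bar f\le3L\}$. Let $V(L,t)$ be the sum of the volumes of the $L$-balls about $p$ for $g(t)$ and $\bar g(t)$. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,L]$, $\chi=0$ on $[2L,\infty)$ and $|\chi'|\le2/L$.

\begin{prop}[Volume flux]\label{flux}
Fix $\eta\in(0,\frac13)$. For $L$ large and any $t\in[0,T]$,
\begin{equation}\label{fluxeq}
\int\chi(\bar f)\,d\bar V_t\le\int\chi(f)\Big(1-\frac a{2n}\Big)dV_t+\frac2L\int_{\{f\le3L\}}\min(w_+,3\eta L)\,dV_t+E,
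\end{equation}
where $E=e^{-cL}+CL^{-1}V(L,s_0)$ and $s_0$ is the first $(\eta,L)$-bad time. The second term in $E$ is omitted if there is no bad time. The constants may depend on $\eta$.
\end{prop}

\begin{proof}
The function $\phi=(4-f/L)_+^2$ has compact support and satisfies $|\nabla\phi|^2=-2\phi\Box\phi$. Using Lemma \ref{algebra}(iv) and $|\nabla a|\le2\sqrt n|\nabla dF|$, integration by parts gives
$$\frac d{ds}\int(9n-a)\phi\,dV_s\le-\int\big(R+|\nabla dF|^2\big)\phi\,dV_s.$$
With \eqref{ft}, \eqref{fd} and volume doubling, this implies for every $s_1$ that
\begin{equation}\label{energy}
\int_{s_1}^T\int_{\{f\le3L\}}\big(|\partial_sf|+|\partial_sF|\big)\,dV_s\,ds\le CV(L,s_1).
\end{equation}

Let $\vartheta$ be a smooth function of $(u-v)/(\eta L)$ that rises from $0$ to $1$ as its argument goes from $2$ to $3$. Put
$$\Theta(u,v)=\vartheta\,\chi(u)+(1-\vartheta)\chi(v).$$
Then $\Theta=0$ for $u\ge3L$, and $\Theta=\chi(v)$ for $u-v\le2\eta L$. Moreover
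$$|\partial_u\Theta|\le C/L,\qquad0\le\Theta\le\chi(u)+\tfrac2L\min\big((u-v)_+,3\eta L\big).$$
Keeping $t$ fixed, define for $s\in[0,t]$
$$I(s)=\int_M\Theta\big(f(x,s),\bar f(F(x,s),t)\big)\,F(\cdot,s)^*d\bar V_t.$$
Since $\det dF\le|\la_n|\le1-a/2n$, the first two terms on the right of \eqref{fluxeq} bound $I(t)$.

At $s=0$ the integrand differs from $\chi(\bar f(\cdot,t))$ only where $\bar f(\cdot,t)\le2L$ and $d_0(p,\cdot)-\bar f(\cdot,t)\ge2\eta L$. There $\bar\vph(\cdot,t)\ge c(L+d_0(p,\cdot))$ by \eqref{ft}. Hence $I(0)$ equals the left side of \eqref{fluxeq} up to $O(e^{-cL})$.

The integrand of $I$ is the pull-back by $(f,F)$ of a fixed $n$-form on $\R\times M$, whose exterior derivative is $\partial_u\Theta\,du\wedge d\bar V_t$. By Stokes' theorem,
$$|I'(s)|\le C\int|\partial_u\Theta|\,\big(|\partial_sf|+|\partial_sF|\big)\,\frac{d\bar V_t}{d\bar V_s}(F)\,dV_s.$$
The density $d\bar V_t/d\bar V_s$ is at most $1$. If $s<s_0$ and $\partial_u\Theta\ne0$, then $y=F(x,s)$ satisfies $\bar f(y,s)-\bar f(y,t)\ge\eta L$, so the density at $y$ is at most $e^{-cL}$ by \eqref{ft}. Now integrate, using \eqref{energy} with $s_1=0$ and with $s_1=s_0$.
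\end{proof}

We first use this to show that the flows are close at large scales.

\begin{prop}\label{nobad}
For each $\eta\in(0,\frac13)$ and all sufficiently large $L$, there is no $(\eta,L)$-bad time.
\end{prop}

\begin{proof}
Suppose that $t$ is bad, say $w(x,t)\ge\eta L$ and $f(x,t)\le3L$. By \eqref{fd}, $F$ shortens the distance from $p$ to $x$ by at least $\eta L/2$. Being $1$-Lipschitz, it shortens by at least $\eta L/4$ the distance between any point of $B_t(p,\eta L/20)$ and any point of $B_t(x,\eta L/20)$. So $\int_\gamma a\ge\eta L/4$ on every minimising geodesic $\gamma$ joining these balls. The segment inequality \cite[Theorem 2.11]{CC1} and volume doubling give
\begin{equation}\label{deficit}
\int_{B_t(p,10L)}a\,dV_t\ge c(\eta)\Vol_tB_t(p,L).
\end{equation}

Apply \eqref{fluxeq} and its barred version with parameters $(\eta',20L)$, where $\eta'\le\eta/20$. There is a first $(\eta',20L)$-bad time $s_0$, since $t$ is such a time. In both inequalities, the last two terms are bounded by
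$$E'=C_n\eta'V(L,t)+C(\eta')L^{-1}V(20L,s_0).$$
Adding the inequalities and using \eqref{deficit} gives $\Vol_tB_t(p,L)\le C(\eta)E'$. Then \eqref{fluxeq} itself gives the same bound for $\bar g(t)$, so $V(L,t)\le C(\eta)E'$. Choosing $\eta'$ small in terms of $\eta$, we find
$$V(20L,s_0)\ge c(\eta)\,L\,V(L,t).$$
We can repeat the argument from the bad time $s_0$. After $n+1$ steps we have $V(20^{n+1}L,s)\ge c(\eta)L^{n+1}$ for some $s$. For large $L$ this contradicts Bishop's inequality.
\end{proof}

Now fix a small $\eta$. For large $L$ we know that $w\le\eta L$ on $\{f\le6L\}$. By Lemma \ref{algebra}(iii) and \eqref{hess},
$$\Box w=-\langle h,\nabla^2\bar f\rangle\le\sqrt t\,\langle h,\overline{\Ric}\rangle+2a/\sqrt t.$$
By Lemma \ref{algebra}(iv), $\Box a\ge0$ everywhere, and $\Box w\le\Box(4\sqrt t\,a)$ where $a\le\frac12$. The inequality
$$w\le(4\sqrt t+2\eta L)\,a+Le^{f+t-6L}$$
holds on $\{f\le6L\}$ wherever $t=0$, $f=6L$ or $a\ge\frac12$. By the maximum principle it holds throughout that set. Thus $w\le3\eta La+e^{-L}$ on $\{f\le3L\}$.

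Insert this into \eqref{fluxeq} and add the barred version. At any fixed time, the quantity
$$J(L)=\int_{\{f\le L\}}a\,dV_t+\int_{\{\bar f\le L\}}\bar a\,d\bar V_t$$
then satisfies $J(L)\le12n\eta\,J(3L)+e^{-cL}$ for all large $L$. Choose $12n\eta=3^{-n-1}$. Since $J(L)\le CL^n$, iteration gives $J(L)\le2e^{-cL}$. But $J$ is nonnegative and nondecreasing in $L$, so $a\equiv0$. Thus $F(\cdot,t)$ is a local isometry, $\partial_tF=\tau(F)=0$, and $F$ is the identity. Therefore $g(t)=\bar g(t)$. \qed

\section{Proof of the comparison lemma, Lemma \ref{comparison}}

We will solve the harmonic map heat flow on a shrinking domain, with Neumann boundary conditions. The concavity of the boundary spoils admissibility slightly, and we keep the error small by moving the boundary inwards quickly. The speed needed depends only on the \emph{logarithm} of the curvature. The following weak estimate, proved in Section \ref{curvsec}, is therefore enough.

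\begin{prop}\label{curv}
If $\Lambda\ge3$ and $d_t(p,x)\le\Lambda\sqrt t$, then $t|\Rm|(x,t)\le\exp(C\log^2\Lambda)$.
\end{prop}

Consider first a time interval $[t_*,2t_*]\subset(0,T]$, and rescale $g$ parabolically so that $t_*=1$. No constant below depends on $t_*$.

\begin{prop}\label{step}
Fix $\Gamma$, let $\Lambda$ be sufficiently large, and put $m=\log\Lambda$ and $\delta=m^{-2}$. Let $U\subset B_0(p,\Lambda)$ be open, and let
$$U'=\{x:d_2(x,M\setminus U)>4m^6\}.$$
Let $\tilde g(s)$, $s\in[0,1]$, be a complete weakly PIC1 flow with sectional curvature at least $-\Gamma$. Let $F_1:(U,g(1))\to(M,\tilde g(0))$ be smooth, with $(1-\delta)^{-1}dF_1$ admissible.

Then there are a finite union of intervals $\mathcal G\subset[1,2]$ with $|\mathcal G|\ge1-\delta$, and a continuous family of smooth maps
$$F(\cdot,t):(U',g(t))\to\big(M,\tilde g(|\mathcal G\cap[1,t]|)\big),\qquad t\in[1,2],$$
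starting at $F_1$, such that $dF$ is admissible and $\partial_tF=\mathbf 1_{\mathcal G}\,\tau(F)$.
\end{prop}

\begin{proof}
Call a quantity \emph{controlled} if it is at most $e^{Cm^2}$. By Proposition \ref{curv}, Shi's estimates \cite{Shi}, \eqref{vol} and \cite{CGT}, the curvature, any fixed number of its derivatives, and the inverse injectivity radius are controlled near $\overline U$ for $t\in[\frac12,2]$.

\emph{The moving domain.} Put $\kappa=m^6$ and $\rho_0=5+3\kappa(t-1)-d_t(\cdot,M\setminus U)$. Then $\partial_t\rho_0\ge3\kappa$. By Lemma \ref{sec}, $\nabla^2\rho_0\ge-C_ng$ at distance at least $1$ from $M\setminus U$. Smooth $\rho_0$ by Riemannian convolution in space \cite{GW} and by averaging backwards in time, at a sufficiently small scale with controlled inverse. We obtain $\rho$ with
\begin{equation}\label{rho}
|\rho-\rho_0|\le1,\qquad|\nabla\rho|\le2,\qquad\partial_t\rho\ge2\kappa,\qquad\nabla^2\rho\ge-C_ng\ \text{ on }\{\rho\le2\}.
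\end{equation}
Let $P\ge\Lambda$ be a controlled bound for the geometry, for the derivatives of $\rho$ up to order $2n+1$, and for $|\partial_t\rho|+|\Delta\rho|$.

We need the zero level of $\rho$ to be quantitatively regular at most times. Yomdin's Sard theorem \cite{Yom} states that if $u$ has $C^{2n+1}$ norm at most $1$ on the unit ball of $\R^n$, then $u(\{|\nabla u|\le\sigma\})$ can be covered by $C_n\sigma^{-1/2}$ intervals of length $\sigma$. Apply it in a controlled number of charts at each time, and use Fubini's theorem. After subtracting a suitable constant in $[0,1]$ from $\rho$, we have
\begin{equation}\label{regular}
|\rho|+|\nabla\rho|\ge\sigma\quad\text{throughout }U,
\end{equation}
except for a set of times of measure at most $P^{-3}$. Here $1/\sigma$ is controlled.

Divide $[1,2]$ into equal cells of length $\theta$, a high power of $\sigma/P$. Call a cell \emph{good} if it contains a time at which \eqref{regular} holds, and let $\mathcal G$ be the union of the good cells. The other cells have total length at most $P^{-3}$. The domains $\Omega_t=\{\rho<0\}\Subset U$ decrease in time. On a good cell they move smoothly, and after parabolic rescaling of the cell to unit length they have uniformly bounded geometry and boundary speed. Let $\mathbf n$ be the outward normal.

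\emph{The barrier.} Solve on $\Omega_t$ the linear problem
$$\partial_t\zeta=\mathbf 1_{\mathcal G}(\Delta\zeta+\kappa\zeta)+Pe^\rho,\qquad\zeta(\cdot,1)=e^\rho,$$
with $\partial_{\mathbf n}\zeta=\kappa\zeta/|\nabla\rho|$ on $\partial\Omega_t$ during good cells. Since $e^\rho$ is a subsolution, $z=\zeta e^{-\rho}\ge1$. The boundary moves inwards at speed $\partial_t\rho/|\nabla\rho|$, so
$$\frac d{dt}\int_{\Omega_t}z^2\le\int_{\Omega_t}\Big[\big(2\kappa+2|\nabla\rho|^2-2\partial_t\rho\big)z^2+2Pz\Big]+\int_{\partial\Omega_t}\frac{2\kappa-\partial_t\rho}{|\nabla\rho|}z^2.$$
By \eqref{rho}, the $L^2$ norm of $z$ is controlled.

On a rescaled good cell, $z$ solves a problem with uniformly bounded coefficients. The $L^2$--$L^\infty$ estimate controls $\sup z$ at the end of each good cell, and during the cell $\sup z$ grows by at most a constant factor. On the other cells $\partial_tz\le P$. Hence $z$ is controlled everywhere, and $z\le e^{m^3}$ for large $\Lambda$.

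Set $\beta=3\zeta^{1/m^3}$. Then $\beta\le9e^{\rho/m^3}$, and $\beta\ge3$ on $\partial\Omega_t$. Outside $\mathcal G$ it is nondecreasing in time, and on good cells
\begin{equation}\label{beta}
\Box\beta\ge m^3\beta,\qquad\partial_{\mathbf n}\beta=m^3\beta/|\nabla\rho|.
\end{equation}

\emph{The flow.} For a large constant $A=A(n,\Gamma)$, define $\alpha(t)$ by
$$\alpha(1)=\delta/2,\qquad\alpha'=-A\alpha-AP(1-\mathbf 1_{\mathcal G}).$$
Then $\alpha\ge10\ep$, where $\ep=c(A)\delta$. We construct $F$ on $\overline{\Omega_t}$, cell by cell, maintaining
\begin{equation}\label{invariant}
\la_1<1-\alpha+\ep\beta,\qquad\Sigma<n-2-\alpha+\beta.
\end{equation}
These hold initially. The first implies $\la_1<1$, and hence implies the second near $\partial\Omega_t$. Outside $\mathcal G$ we freeze both $F$ and the target metric. The $\la_i$ then change at rate at most $C_nP$, so \eqref{invariant} persists.

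At the start of a good cell, compose $F$ with a map that is the identity outside a thin collar of the boundary, does not expand in the normal direction, and is constant in that direction near the boundary. This increases the local supremum of $\la_1$ arbitrarily little, so it preserves \eqref{invariant}. Now solve $\partial_tF=\tau(F)$ with $dF(\mathbf n)=0$. This is a standard parabolic boundary value problem with compatible data, cf.\ \cite{Ham75}.

Suppose one of the inequalities \eqref{invariant} first becomes an equality at an interior point. Write the left side as a linear function of $dF$, using a maximising pair of unit vectors or a maximising isometry, and extend these by parallel transport. By Lemma \ref{algebra}(i) or (ii), and \eqref{beta},
$$0\le C_n\Gamma(\alpha+\beta)-A\alpha-\ep m^3\beta.$$
This is impossible when $A$ and then $m$ are large.

At a boundary point only the first inequality can fail. The maximising unit vector $\xi$ is then tangent to the boundary. Differentiating $dF(\mathbf n)=0$ along $\xi$ gives
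$$\partial_{\mathbf n}|dF(\xi)|=-\la_1\frac{\nabla^2\rho(\xi,\xi)}{|\nabla\rho|}\le\frac{C_n}{|\nabla\rho|}<\ep\,\partial_{\mathbf n}\beta,$$
which is again impossible.

Integrating Lemma \ref{algebra}(iv) over $\Omega_t$ bounds $\iint|\partial_tF|^2$ on the cell, since the boundary terms are bounded. Together with the Lipschitz bound, this keeps the image in a bounded subset of the complete manifold $(M,\tilde g(1))$. Parabolic estimates therefore continue the solution across the cell.

Finally, on $U'$ we have $\rho\le-m^4$, so $\beta\le\alpha$ and $dF$ is admissible.
\end{proof}

We return to the original scale. Given a large $L$, put $t_j=2^{-j}T'$, $\Lambda_j=L/\sqrt{t_j}$ and $\delta_j=(\log\Lambda_j)^{-2}$. Then
$$\sum_j\delta_j\le C/\log L,\qquad\sum_j\sqrt{t_j}\,(\log\Lambda_j)^6\le C(\log L)^6.$$
For $J$ sufficiently large, the identity from $(B_0(p,L),g(t_J))$ to $(M,(1-1/L)\bar g(t_J))$ is admissible. Take $F$ to be the identity until time $t_J$. Then apply Proposition \ref{step} on $[t_j,2t_j]$ for $j=J,\dots,1$, each time first multiplying the target metric by $(1-\delta_j)^2$.

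The target metric at time $t$ has the form $\mu(t)\bar g(s(t))$, where $s'=\mathbf 1_{\mathcal G}/\mu$ for $t>t_J$. Both $\mu(t)$ and $s(t)/t$ tend uniformly to $1$ as $L\to\infty$. In particular $s(t)<T$, and Lemma \ref{sec} provides a uniform $\Gamma$. The resulting map $F^L$ is defined at all points whose $d_T$-distance from $M\setminus B_0(p,L)$ exceeds $C(\log L)^6$. By \eqref{logc}, these sets exhaust $M$ along a sequence $L\to\infty$.

On a fixed compact set, $a$ satisfies Lemma \ref{algebra}(iv) during good cells, has time derivative bounded below at other times, and only jumps upwards. Integrating against a fixed cut-off bounds $\iint\mathbf 1_{\mathcal G}|\nabla dF^L|^2$ locally, independently of $L$. Hence $\partial_tF^L$ is locally bounded in $L^2$. With the Lipschitz bound, the maps $F^L$ are locally bounded and equicontinuous as maps into $(M,\bar g(T))$.

A subsequence converges locally uniformly. The differentials converge in $L^2_{loc}$ by interpolation, since the measure of the times outside good cells tends to zero. The limit is a weak solution of $\partial_tF=\tau(F)$ with admissible differential, starting at the identity. As $dF$ is bounded, it is smooth up to $t=0$. This proves Lemma \ref{comparison}. \qed

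\section{Estimating the curvature}\label{curvsec}

We now prove Proposition \ref{curv}. The idea is to find a scale at which the manifold carries a strictly convex function, and to dominate the Ricci tensor by the Hessian of its heat flow. Averaging distance functions to gain strict convexity is a device familiar from Perelman's work on Alexandrov spaces.

Let $v=c\Lambda^{-n}$ with $c$ small, and $\mathcal A=\exp(C_1\log^2v)$ with $C_1=C_1(n)$ large. It suffices to rule out $tR(x,t)\ge\mathcal A^4$. In the rest of this section, constants depend only on $n$.

Point-picking as in \cite[\S10]{Per} gives $(x_0,t_0)$ with $t_0\in[t/2,t]$, $d_{t_0}(p,x_0)\le(\Lambda+1)\sqrt t$ and $Q=R(x_0,t_0)\ge R(x,t)$, such that $R(y,s)\le2Q$ whenever
$$t_0-\mathcal A/Q\le s\le t_0,\qquad d_s(p,y)\le d_{t_0}(p,x_0)+\mathcal A/\sqrt Q.$$
Rescale so that $Q=1$, and translate time so that $t_0=0$. By the distance estimate \cite[Lemma 8.3(b)]{Per}, Lemma \ref{sec} and \eqref{vol}, the following hold for $-c\mathcal A\le t\le0$:
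\begin{gather*}
|\Rm|\le C\ \text{ on }B_t(x_0,\mathcal A/2),\qquad\sec\ge-\mathcal A^{-2}\ \text{ on }M,\\
\nu(r,t):=r^{-n}\Vol_tB_t(x_0,r)\ge v\quad\text{for }r\le\mathcal A.
\end{gather*}

\emph{Choice of scale.} Put $N=v^{-3}$, $r_j=N^{3j}$ and $\theta_j=Nr_j$ for $j\ge1$. By \eqref{pet}, the set $B_{-\theta_j}(x_0,r_j)$ loses at most a fraction $C\theta_j/(vr_j^2)\le v$ of its volume by time $0$. Since distances decrease,
$$(1-v)\,\nu(r_{j+1},-\theta_{j+1})\le\nu(r_{j+1},-\theta_j).$$
Fix a small $\ep=\ep(n)$; we may assume $v\ll\ep$. As $v\le\nu\le C$, there is some $j\le C\log(1/v)$ such that, with $r=r_j$, $A=r_{j+1}$ and $\theta=\theta_j$,
\begin{equation}\label{cone}
\nu(r,-\theta)\le(1+\ep)\,\nu(A,-\theta).
\end{equation}
The choice of $C_1$ ensures that all the scales used are much smaller than $\mathcal A$. Put $D=N^2r$.

\emph{A convex function.} Work at time $-\theta$. Let $Y=B(x_0,A)\setminus B(x_0,\ep A)$ and $b_y=d(y,x_0)-d(y,\cdot)$. We claim that for each $z\in B(x_0,D)$,
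\begin{equation}\label{many}
\Vol\{y\in Y:b_y(z)>-r\}\ge c\Vol B(x_0,A).
\end{equation}
By \eqref{cone}, the ball $B(x_0,\ep A)$ takes up at most a fraction $2\ep^n$ of $B(x_0,A)$. This proves the claim when $s=d(x_0,z)<r$.

If $s\ge r$, consider the sector formed by the maximal minimising geodesics from $x_0$ that meet $B(z,s/4)$. It occupies a definite fraction of $B(x_0,2s)$. Bishop--Gromov for the complementary sector, together with \eqref{cone}, shows that it also occupies a definite fraction of $B(x_0,A)$. Its points $y\in Y$ satisfy $b_y(z)\ge s/2$, so \eqref{many} follows.

Choose a nondecreasing $C^{1,1}$ function $\Psi$ that equals $(r+b)_+^2$ for $b\le D$ and is constant for $b\ge2D$, with $\Psi'\le2(r+b)_+$ and $\Psi''\ge-C$. By Hessian comparison, in the sense of distributions,
$$\nabla^2\Psi(b_y)\ge\Psi''(b_y)\,db_y\otimes db_y-CN^{-1}g\qquad(y\in Y).$$
For a unit vector $\xi$ at $z$, the points $y\in Y$ with $|db_y(\xi)|\le\sigma$ have volume at most $C\sigma A^n$, by Bishop's inequality at $z$. Take $\sigma=cv$ and use \eqref{many}. The average of $\Psi(b_y)$ over $Y$ then has Hessian at least $cv^2g$ on $B(x_0,D)$. After normalising and smoothing \cite{GW}, we have a smooth function $u$ with
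\begin{gather*}
\nabla^2u\ge g\ \text{ on }B(x_0,D/2),\qquad\nabla^2u\ge-Cv^{-2}g\ \text{ on }M,\\
|\nabla u|\le Cv^{-2}\min\big(r+d(x_0,\cdot),D\big).
\end{gather*}

\emph{Its evolution.} Evolve $u$ and $f=d(x_0,\cdot)$ by the heat equation from time $-\theta$. Since $|\nabla u|$ is a subsolution, $|\nabla u|\le Cv^{-2}(r+f)$. The set $B_{-\theta}(x_0,r)$ retains most of its volume, so it contains a point at which $\int_{-\theta}^0R\,dt\le1$. By \eqref{ft}, $f(\cdot,0)\le Cr$ at that point, and hence on $B_0(x_0,1)$. Therefore
\begin{equation}\label{grad}
|\nabla u|(\cdot,0)\le Cv^{-2}r\quad\text{on }B_0(x_0,1).
\end{equation}

The tensor $k=\nabla^2u-g-2(t+\theta)\Ric$ solves $\Box_Lk=0$. On the region $\{d_t(x_0,\cdot)\le D/2\}$ it is initially nonnegative, and $\tr_Pk\ge-Cv^{-2}D$ at all times by the last assertion of Lemma \ref{heat}. Construct $\hat d$ with centre $x_0$, starting at time $-\theta$, and put
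$$\psi=\exp\big(\hat d+C(t+\theta)-D/4\big).$$
Then $\Box_L(\psi g)>0$ on the region, and $\psi\ge e^{D/4}$ on its lateral boundary. By \eqref{null}, $k+\psi g$ remains two-nonnegative. Since $D=N\theta$, we have $\psi\le1$ on $B_0(x_0,1)$ at time $0$. Taking the trace gives $\Delta u\ge2\theta R$ there.

By Shi's estimates, $R\ge\frac12$ on $B_0(x_0,c)$. Integrating against a cut-off on this ball, and using \eqref{grad} and volume doubling, we obtain $\theta\le Cv^{-2}r$. But $\theta=v^{-3}r$, a contradiction for small $v$. \qed

\section{Proof of the distance estimate, Lemma \ref{distance}}

Now $n=3$. In view of \eqref{dist}, we seek points with bounded $\vph$ near every point of a large sphere.

We first record a pinching estimate. Let $r_1\le r_2\le r_3$ be the Ricci eigenvalues and $\kappa=(r_3-r_1-r_2)_+$. Hamilton's evolution equations \cite{Ham} give $\Box r_1\ge(r_3-r_2)^2\ge\kappa^2$ and $\Box\kappa\le0$. For $s>0$, the subsolution $(t-s)\kappa^2-r_1$ is bounded above on $M\times[s,T]$ by Lemma \ref{sec}, so it is nonpositive. Letting $s\to0$ gives
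\begin{equation}\label{pinch}
R\le2(r_1+r_2)+\sqrt{r_1/t}.
\end{equation}

The next proposition rests on two competing facts. By \eqref{pet}, a ball needs some time to lose its volume. By \eqref{dist}, only a short portion of any initial geodesic can be in the middle of this process at a given moment.

\begin{prop}\label{erosion}
Fix $c_0>0$, let $L\ge1$ and $V=\Vol_0B_0(p,L)$. Let $y_1,y_2\in B_0(p,3L)$, and let $G\subset B_0(p,2L)$ be measurable. Suppose that at each $z\in G$ the $g(0)$-gradients $\xi_i=\nabla d_0(y_i,\cdot)$ exist, and
$$d_0(y_i,z)\ge c_0L,\qquad|\langle\xi_1,\xi_2\rangle|\le\tfrac12,\qquad\Vol_0B_0(z,1)\ge c_0/L.$$
Then for all sufficiently small $T_0$, independently of $L$,
$$\Vol_0\{z\in G:\vph(z,T_0)\ge1\}\le C(c_0)\,T_0^{1/8}\,V.$$
\end{prop}

\begin{proof}
For $t=2^{-k}T_0$, $k\ge1$, put $\ep=t^{1/8}$ and
$$Z=\{z\in G:\vph(z,t)\le1,\ \vph(z,2t)-\vph(z,t)\ge\ep\}.$$
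For small $T_0$ the numbers $\ep$ sum to less than $1$. Thus every $z\in G$ with $\vph(z,T_0)\ge1$ lies in one of the sets $Z$. It suffices to prove $\Vol_0Z\le C\ep V$.

For $z\in Z$, let $\sigma(z)$ be the first time at which $\vph(z,\cdot)=\vph(z,t)+\ep$. Up to that time the metrics at $z$ are uniformly equivalent, so $\sum_i\Ric(\xi_i,\xi_i)\ge c(r_1+r_2)$. By \eqref{pinch} and Cauchy--Schwarz, $\int_t^{\sigma(z)}(r_1+r_2)\ge c\ep^2$. Hence for some $i\in\{1,2\}$,
\begin{equation}\label{short}
|\xi_i(z)|_{g(s)}\le1-c\ep^2\qquad\text{for all }s\ge\sigma(z).
\end{equation}

For $s\in[t,3t]$, let $W_s$ consist of those $z\in Z$ with $\sigma(z)\le s$ that lie within $d_0$-distance $2\sqrt t$ of a point where $\vph(\cdot,s)\le3$. By \eqref{dist}, we have $d_s\ge d_0-C\sqrt t$ on $W_s\times W_s$. So on any $g(0)$-minimising geodesic from $y_i$, the points of $W_s$ satisfying \eqref{short} for that $i$ have total length at most $C\sqrt t\,\ep^{-2}$. In polar coordinates about $y_i$, the volume density at radii in $[c_0L,5L]$ is at most $C$ times its average over $[c_0L/2,c_0L]$. Therefore
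\begin{equation}\label{W}
\Vol_0W_s\le C\sqrt t\,\ep^{-2}V/L.
\end{equation}

Partition $Z$ into sets $Q\subset B_Q=B_0(z_Q,\sqrt t)$, with $z_Q\in Z$ and the concentric balls of half the radius disjoint. Call $z\in Q$ \emph{early} if the set
$$Q_z=\{z'\in Q:\sigma(z')\ge\sigma(z)\}$$
has initial volume at least $\ep\Vol_0B_Q$. The points that are not early have total initial volume at most $\sum\ep\Vol_0B_Q\le C\ep V$.

Let $z$ be early. At time $\sigma(z)$ we have $\vph\le2$ on $Q_z$, so its volume is at least $c\ep t^{3/2}/L$. By \eqref{pet}, it loses volume at rate at most $C\sqrt t$. It therefore retains half of its volume for a further time $c\ep t/L$, during which it contains a point with $\vph\le3$. Thus $z\in W_s$ for a set of times $s$ of measure at least $c\ep t/L$. Integrating \eqref{W} over $[t,3t]$ shows that the early points have initial volume at most $C\sqrt t\,\ep^{-3}V=C\ep V$.
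\end{proof}

To find suitable sets $G$ we use the asymptotic cones $X=\lim(M,L_j^{-1}d_0,p)$. By Colding and Naber \cite{CN}, each has a dimension $k\in\{1,2,3\}$ such that the points with unique tangent cone $\R^k$ have full renormalised measure; in particular they are dense. If $k=1$, then $X$ is a line or a half-line, by Honda \cite{Hon}. Unmarked balls and volumes below refer to $g(0)$.

\emph{Case 1: some asymptotic cone has $k\ge2$.} Let $x\in X$ be a point with tangent cone $\R^k$, within distance $\frac1{10}$ of the unit sphere, and let $x_j\to x$. Fix a small $\delta$. By Cheeger--Colding theory \cite{CC1,CC2}, there is $r_0\in(0,\frac1{10})$ such that the following holds for large $j$, with $L=L_j$ and $r=r_0L$. There are points $y_1,y_2\in B(p,3L)\setminus B(x_j,400r)$ and a harmonic map $u:B(x_j,200r)\to\R^2$ with $|\nabla u|\le C$, such that the function
$$\sum_i|\nabla u_i-\nabla d_0(y_i,\cdot)|^2+\sum_{i,l}|\langle\nabla u_i,\nabla u_l\rangle-\delta_{il}|+r^2|\nabla^2u|^2$$
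has average at most $\delta^2$. By the maximal inequality, there is a set $G'\subset B(x_j,r)$ of at least half the volume, such that its average over $B(z,s)$ is at most $\delta$ for all $z\in G'$ and $s\le100r$. After removing a null set, $|\langle\xi_1,\xi_2\rangle|\le\frac12$ on $G'$.

We claim that if $\delta$ is a sufficiently small absolute constant, then
\begin{equation}\label{bilip}
|u(z)-u(z')|\ge\tfrac12d_0(z,z')
\end{equation}
whenever $z\in G'$, $\Vol B(z,1)\le\delta$ and $1\le d_0(z,z')\le2r$. Otherwise, rescale a sequence of counterexamples with $\delta\to0$ so that $d_0(z,z')=1$. By Bishop--Gromov the sequence collapses, so its limit has Hausdorff dimension at most $2$ \cite[Theorem 3.1]{CC2}. By the almost splitting theorem \cite{CC1}, in the form of \cite[Lemma 1.21]{ChN}, the ball of radius $2$ in the limit is a ball in a product $\R^2\times Y$, and $u-u(z)$ converges to the first projection. Failure of \eqref{bilip} means that $Y$ contains a nontrivial segment. The dimension is then at least $3$, a contradiction.

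For $c_0$ small, let $G''$ be the set of $z\in G'$ with $\Vol B(z,1)<c_0/L$. By \eqref{bilip}, a $1$-separated subset of $G''$ has at most $CL^2$ points. Hence $\Vol G''\le Cc_0L$. On the other hand, $\Vol G'\ge cV\ge cL$, by volume doubling and the Calabi--Yau theorem that volume grows at least linearly \cite{Yau}. So for a small $c_0$ independent of $j$, the set $G=G'\setminus G''$ satisfies the hypotheses of Proposition \ref{erosion} and has volume at least $cV$. For a small $T_0$ independent of $j$, it therefore contains a point with $\vph(\cdot,T_0)\le1$.

Do this for finitely many points $x$ whose $\frac1{10}$-balls cover the unit sphere of $X$. For large $j$, each point of $\partial B(p,L_j)$ is then within distance $L_j/4$ of a point with $\vph(\cdot,T_0)\le1$. By \eqref{dist},
$$d_{T_0}(p,\partial B(p,L_j))\ge L_j/2-C.$$

\emph{Case 2: some asymptotic cone is a half-line.} Blowing down once more, we may assume that the base point is the endpoint. By Lemma \ref{survive} and \eqref{dist}, there are points $z_j$ with
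$$d_T(p,z_j)=L_j+O(1),\qquad d_0(p,z_j)=L_j+O(\log L_j).$$
The whole of $\partial B(p,L_j)$ lies within distance $o(L_j)$ of $z_j$, so its $d_T$-distance from $p$ is at least $L_j-o(L_j)$.

\emph{Case 3: every asymptotic cone is a line.} Each large sphere $\partial B(p,L)$ then consists of two clusters of diameter $o(L)$, at distance $2L-o(L)$ from each other. Following the clusters as $L$ increases, we see that the complement of a large closed ball is the disjoint union of two open sets, each containing one cluster of every larger sphere. The argument of Case 2 applies in each of them. This proves Lemma \ref{distance}, and with it Theorem \ref{main}. \qed

\section{Further refinements}\label{further}

In higher dimensions, \eqref{logc} follows from hypotheses on the initial metric that are much weaker than uniform non-collapsing.

\begin{thm}
Let $(M^n,g_0)$ be complete and noncompact, and suppose that one of the following holds.
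\begin{enumerate}
\item[(a)] Some asymptotic cone of $g_0$ is a half-line.
\item[(b)] There are $v>0$ and $L_j\to\infty$ such that each point of $\partial B_0(p,L_j)$ lies within distance $L_j/3$ of a point $y$ with $\Vol_0B_0(y,1)\ge v$.
\end{enumerate}
Consider two complete weakly PIC1 Ricci flows starting at $g_0$. In case (a) they agree for as long as both exist. In case (b) they do so up to a positive time depending only on $n$ and $v$.
\end{thm}

\begin{proof}
Case 2 above did not use the dimension, so (a) implies \eqref{logc}. For (b) we use the local curvature estimate for weakly PIC1 flows, due to Lai \cite{Lai1} following Simon and Topping. It states that $\Vol_0B_0(y,1)\ge v$ implies $|\Rm|\le C(n,v)/t$ on $B_t(y,\frac12)$ for $t\le T(n,v)$. By \cite[Lemma 8.3(b)]{Per}, we then have $d_t(p,y)\ge d_0(p,y)-C$. Hence $d_t(p,\partial B_0(p,L_j))\ge L_j/3-C$. In both cases Theorem \ref{general} applies.
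\end{proof}

\end{document}
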